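\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Kor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cd}{cd}

\title{Cancellation of vector bundles over rings of small cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $R$ be a commutative algebra of finite Krull dimension $d$ over an algebraically closed field $k$ with $d!\in k^{\times}$. We prove that projective $R$-modules of rank $r$ are cancellative if the residue fields of $R$ have cohomological dimension $\leq r+1$ and $\Spec(R)$ has \'etale cohomological dimension $\leq 2r$. The algebra may be singular or non-Noetherian, and $d$ may be arbitrarily large compared to $r$. Neither bound can be raised. As consequences, we obtain cancellation in rank $\geq e-1$ for affine schemes of relative dimension $e$ over valuation rings containing $\mathbb{Q}$ with algebraically closed fraction field, and a similar theorem for affinoid algebras.
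\end{abstract}

\tableofcontents

\section{Introduction}

Cancellation theorems usually compare the rank of a projective module with the Krull dimension of the ring. Let $R$ be an affine algebra of dimension $d$ over an algebraically closed field $k$. Suslin proved in \cite{S1} that projective $R$-modules of rank $\geq d$ are cancellative. He later suggested the bound $(d+1)/2$, as in topology (cf. the introduction of \cite{F}), but Mohan Kumar found counterexamples of rank $d-2$ in \cite{MK}. The remaining case of rank $d-1$ became known as Suslin's cancellation conjecture. Under restrictions on the characteristic, it was proven for free modules over normal algebras of dimension $\geq 4$ by Fasel, Rao and Swan in \cite{FRS} and for smooth threefolds by Asok and Fasel in \cite{AF}. Syed proved it in \cite{Sy} for modules with trivial Chern classes over smooth fourfolds with $char(k)\neq 2,3$, and Fasel in \cite{F} for all smooth algebras with $d!\in k^{\times}$.

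In this paper, we show that the two bounds $d-1$ and $d/2$ measure two different cohomological dimensions and that the Krull dimension can be removed from the bound on the rank altogether.

We keep the plan of \cite{FRS} and \cite{Sy}, which has two ingredients:

\begin{itemize}
\item[1)] A unimodular row of the form $(a_{1},\dots,a_{r},a^{r!})$ is completable (cf. \cite{S2}).
\item[2)] The rows in question can be brought into this form. One cuts down to a smooth threefold and uses the Vaserstein symbol.
\end{itemize}

The hypothesis on Chern classes in \cite{Sy} compensates for the lack of 1) for non-free modules. Our first result supplies it. From now on, $k$ is an algebraically closed field or the field $\mathbb{Q}(\sqrt{-1})$, and $k$-algebras need not be finitely generated. We prove (cf. Theorem \ref{T3.1}):

\medskip\noindent
\textbf{Theorem 1.} For all $r\geq 2$ and $d\geq 0$ there is a power $N$ of $d!$ with the following property. If $R$ is a $k$-algebra of Krull dimension $\leq d$, $P$ is a projective $R$-module of rank $r$ and $(p,a)\in P\oplus R$ is unimodular, then $(P\oplus R)/R(p,a^{N})\cong P$.
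\medskip

In place of 2), we study the whole space of $N$th roots of a unimodular element. Its homotopy groups are torsion, and we show that over a henselian local ring it depends only on the residue field, however singular the ring is. If the residue fields have cohomological dimension $\leq r+1$, the existence of a root then becomes a problem in \'etale cohomology. This gives (cf. Theorem \ref{T3.2}):

\medskip\noindent
\textbf{Theorem 2.} Let $R$ be a $k$-algebra of finite Krull dimension and let $P$ be a projective $R$-module of rank $r\geq 2$. Assume that
\begin{itemize}
\item[(a)] every residue field of $R$ has cohomological dimension $\leq r+1$;
\item[(b)] $\Spec(R)$ has \'etale cohomological dimension $\leq 2r$.
\end{itemize}
If $N\cdot r!\in k^{\times}$, then every unimodular element of $P\oplus R$ can be transformed into one of the form $(p,a^{N})$ by an automorphism which is homotopic to the identity.
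\medskip

Together, these theorems yield our main result (cf. Theorem \ref{T3.3}):

\medskip\noindent
\textbf{Theorem 3.} Let $R$ be a $k$-algebra of finite Krull dimension $d$ with $d!\in k^{\times}$. If (a) and (b) hold for an integer $r$, then every projective $R$-module of rank $\geq r$ is cancellative.
\medskip

Both (a) and (b) are sharp (cf. Proposition \ref{P3.7}). For affine algebras, Theorem 3 gives the cancellation theorems of \cite{Sy} and \cite{F}, with the same hypothesis on the characteristic and without smoothness. Its main interest, however, is that it applies beyond affine algebras and in ranks far below the Krull dimension (cf. Corollaries \ref{C3.4}--\ref{C3.6}):

\medskip\noindent
\textbf{Theorem 4.} Projective $R$-modules of rank $r$ are cancellative in the following cases:
\begin{itemize}
\item[i)] $k$ is algebraically closed, $d!\in k^{\times}$, the residue fields of the $k$-algebra $R$ have transcendence degree $\leq d$ and cohomological dimension $\leq c$, and $r\geq\max(c-1,d/2)$.
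\item[ii)] $R$ is finitely presented with fibers of dimension $\leq e$ over a valuation ring which contains $\mathbb{Q}$ and has algebraically closed fraction field, and $r\geq e-1$.
\item[iii)] $R$ is an affinoid algebra of dimension $d$ over an algebraically closed complete non-archimedean field in whose residue field $d!\neq 0$, and $r\geq d-1$.
\end{itemize}

For example, by ii) all vector bundles of rank $3$ on an affine fourfold over such a valuation ring are cancellative, although the Krull dimension can be arbitrarily large. We do not prove Theorem 3 in characteristic $p\leq d$ or for rings which contain no field.

We now indicate related work and the sources of our methods. Recent results on real and on singular affine varieties can be found in \cite{BFL} and \cite{FY}. Suslin's matrices were used to bound obstruction groups in \cite{F}, and the identification of the power operation with a degree map is the basis of the sum formula in \cite{Sy}. Our descent argument follows \cite{Sch} and \cite{AHW1}. The rigidity argument extends that of Suslin and Voevodsky in \cite{SV}, and the simplicial rings it uses are Levine's tubular neighborhoods from \cite{L3}. Resolutions of motivic spaces by effective spectra are central in \cite{ABH}. The reduction of \'etale descent to residue fields goes back to Thomason's work \cite{Th}.

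Section \ref{2.1} treats descent over singular rings. In Section \ref{2.2}, we collect the results from motivic homotopy theory that we use and resolve the power operation by spectra. These spectra are studied in Section \ref{2.3}, and Section \ref{2.4} draws the consequences for spaces of roots. The theorems above are proven in Section \ref{3}.

\section{Preliminaries}

Rings are commutative, and projective modules are finitely generated of constant rank. A projective $R$-module $P$ is cancellative if $P\oplus R^{m}\cong Q\oplus R^{m}$ implies $P\cong Q$. This always holds in rank $\leq 1$, by taking determinants. We write $\cd_{\ell}(R)$ for the cohomological dimension of $\Spec(R)$ for $\ell$-primary torsion \'etale sheaves. Residue fields are taken at all prime ideals.

Let $Um(P\oplus R)$ be the set of unimodular elements of $P\oplus R$. For $x=(p,a)$ in this set, we put
\[
P(x)=(P\oplus R)/Rx,\qquad \mu_{N}(x)=(p,a^{N}).
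\]
Suslin's theorem from \cite{S2} says that $P(\mu_{r!}x)$ is free if $P$ is free of rank $r$.

For an $R$-algebra $A$, let $A[\Delta^{m}]=A[t_{0},\dots,t_{m}]/(\sum t_{i}-1)$ and let
\[
\cS_{P}(A)=Um\bigl((P\oplus R)\otimes_{R}A[\Delta^{\bullet}]\bigr).
\]
We write $\cS_{n}(A)$ for this simplicial set if $P=R^{n-1}$.

\begin{Def}
For fixed $N$ and $x\in Um(P\oplus R)$, the space of roots $\cF_{x}(A)$ is the homotopy fiber of $\mu_{N}:\cS_{P}(A)\rightarrow\cS_{P}(A)$ over $x$.
\end{Def}

These functors commute with filtered colimits in $A$. All sheaves of spaces, limits and fibers are meant in the homotopical sense. We will use \cite[Theorem 3.18]{CM}:

\begin{Thm}\label{HomotopyDimension}
Let $R$ be any ring of Krull dimension $\leq d$. A map of Nisnevich sheaves of spaces on $\Spec(R)$ which has $(d-1)$-connected fibers on all stalks is surjective on $\pi_{0}$ of global sections.
\end{Thm}

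\subsection{Patching and descent}\label{2.1}

We need Quillen's patching theorem for \'etale coverings.

\begin{Lem}\label{Patching}
Let $A\rightarrow A'$ be a faithfully flat \'etale map of $k$-algebras and let $M$ be a projective module over $S=A[t_{1},\dots,t_{m}]$. If $M\otimes_{A}A'$ is extended from $A'$, then $M$ is extended from $A$.
\end{Lem}

\begin{proof}
By a limit argument and \cite[Theorem 1]{Q}, we may assume that $A$ is Noetherian and local with maximal ideal $\mathfrak{m}$. After shrinking, $A'=C_{g}$ with $C=A[y]/(f)$, where $f$ is monic, $g=f'g_{1}$ and $g$ is not nilpotent in $C/\mathfrak{m}C$. As $k$ is infinite, a translation of $y$ makes $f(0)$ a unit.

For a function $a$ on an $S$-scheme, let $M(a)$ be the pullback of $M$ along $t_{i}\mapsto at_{i}$. We have to show $M(1)\cong M(0)$. Over $(S\otimes_{A}C_{g})[a,b]$ there is an isomorphism $M(a+b)\cong M(a)$ which is the identity for $b=0$. Clearing denominators in it and in its inverse, we find $c\geq 1$ and an isomorphism
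\[
\theta:M(a+g^{c}b)\xrightarrow{\cong}M(a)
\]
over $(S\otimes_{A}C)[a,b]$ which is the identity for $b=0$.

Let $\pi:W\rightarrow\PP^{1}_{A}$ be the map which is an isomorphism outside $V(f)$ and which is given over $\A^{1}_{A}$ by the hypersurface $fu_{0}=g^{3}u_{1}$ in $\A^{1}_{A}\times\PP^{1}$. Put $u=u_{1}/u_{0}$ and $\Gamma=\{u=0\}\subset W$. Near $\Gamma$, Taylor's formula gives
\[
f(y+g^{2}z)=f'g^{2}\,(g_{1}u+z+g_{1}gz^{2}H)
\]
for some $H\in A[y,z]$. Along $\Gamma$, the last factor has the simple root $z=0$. It therefore defines an \'etale neighborhood $W'$ of $\Gamma$ on which $\tilde{y}=y+g^{2}z$ is a root of $f$ and $g(\tilde{y})$ is a unit multiple of $g(y)$. We regard $W'$ as a $C$-scheme via $\tilde{y}$.

For $h\in A[y]$, write $g^{c+4}h=qf+\rho$ with $\deg\rho<\deg f$. A non-zero ideal of $C/\mathfrak{m}C$ is generated by a proper divisor of $f$, whose constant term is non-zero. Hence we can choose $h$ such that $\rho(0)=f(0)$. The function
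\[
\phi=\rho/f=-q+g^{c+1}h/u
\]
is regular on $W\setminus\Gamma$, with $\phi(0)=1$ and $\phi(\infty)=0$. Over $W'\setminus\Gamma$, the map $\theta$ gives an isomorphism $M(\phi)\cong M(-q)$ which is the identity where $g=0$. We use it to glue $M(\phi)$ on $(W\setminus\Gamma)_{S}$ and $M(-q)$ on $W'_{S}$ to a vector bundle on $W_{S}$.

The positive-dimensional fibers of $W_{S}\rightarrow\PP^{1}_{S}$ are projective lines over points with $f=g=0$, and the bundle is trivial on them. A trivialization lifts to all infinitesimal neighborhoods, because quotients of trivial bundles on $\PP^{1}$ have no $H^{1}$. Moreover, $\pi_{*}\cO=\cO$, as one sees from the resolution $\cO(-1)\rightarrow\cO$ of the hypersurface. By the theorem on formal functions, the bundle descends to $\PP^{1}_{S}$. Its restriction to either standard affine line is extended from $S$ by \cite[Theorem 2]{Q}. So its restrictions to the sections $0$, $1$ and $\infty$ are isomorphic, and $M(1)\cong M(0)$.
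\end{proof}

The realization of a levelwise cartesian square of simplicial spaces is cartesian if the simplicial sets $\pi_{0}$ of the terminal vertex and of one adjacent vertex are constant (cf. \cite[Section 4.2]{AHW1}). We refer to this as the realization lemma.

\begin{Prop}\label{Descent}
Let $P$ and $Q$ be projective modules of rank $r$ over a $k$-algebra $R$.
\begin{itemize}
\item[1)] The functor $A\mapsto Isom(P\otimes A[\Delta^{\bullet}],Q\otimes A[\Delta^{\bullet}])$ defines a Nisnevich sheaf on $\Spec(R)$.
\item[2)] So does $\cS_{P}$, provided that $P(x)$ is extended from $A$ for every \'etale $R$-algebra $A$ and every simplex $x$ of $\cS_{P}(A)$.
\end{itemize}
\end{Prop}

\begin{proof}
It suffices to check that affine Nisnevich squares are sent to cartesian squares (cf. \cite[Sections 2.3 and 3.3]{AHW1}). Let $\cV_{r}(A)_{m}$ be the groupoid of projective $A[\Delta^{m}]$-modules of rank $r$ which are extended from $A$. For fixed $m$, it satisfies descent by Lemma \ref{Patching}. Its $\pi_{0}$ does not depend on $m$. By the realization lemma, $\cV_{r}(A)=|\cV_{r}(A)_{\bullet}|$ satisfies descent, and the functor in 1) is the space of paths from $P$ to $Q$ in $\cV_{r}$.

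Under the hypothesis of 2), the same lemma identifies the fiber of $\cV_{r}\rightarrow\cV_{r+1}$ over $P\oplus R$ with the simplicial set of pairs $(x,\xi)$, where $x$ is a simplex of $\cS_{P}$ and $\xi$ is a linear form with $\xi(x)=1$. Such forms extend from $\partial\Delta^{m}$ to $\Delta^{m}$, so forgetting $\xi$ is a trivial Kan fibration.
\end{proof}

\subsection{Motivic homotopy theory}\label{2.2}

We evaluate motivic spaces and spectra over $k$ on ind-smooth $k$-algebras, such as fields, by passing to colimits. For such an algebra $A$, the spaces $\cS_{n}(A)$ and $\cV_{r}(A)$ are the values of the motivic spaces $\A^{n}\setminus 0$ and $BGL_{r}$ (cf. \cite{AHW1} and \cite[Section 4.2]{AHW2}). Motivic localization preserves connectivity and fiber sequences with simply connected base (cf. \cite[Chapter 6]{Mo}).

Write $\G$ for the pointed multiplicative group. If $M$ is a strictly $\A^{1}$-invariant sheaf, the cohomology of a smooth local scheme of dimension $c$ with support in its closed point $y$ is the contraction $M_{-c}(k(y))$, placed in degree $c$. Contraction is an exact functor (cf. \cite{Mo}).

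We need the following results on stable motivic homotopy theory. Here $F$ is an infinite perfect field and $\ell$ is a prime invertible in $F$.

\begin{itemize}
\item[(S1)] The category of effective motives over $F$ with $\Z/\ell$-coefficients is generated by the motives of smooth projective varieties (cf. \cite{Bo}).
\item[(S2)] Let $E$ be a $\PP^{1}$-spectrum with slice tower $f_{j}E$ and slices $s_{j}E$. Then $s_{j}E/\ell=M_{j}(j)[j]$ for an effective motive $M_{j}$ with $\Z/\ell$-coefficients. If $E$ is connective, so are $f_{j}E$ and hence $M_{j}$ (cf. \cite{L1}, \cite{L2} and \cite{HKO}).
\item[(S3)] If $F$ has finite cohomological dimension and $E$ is compact, then for all $i$ and $\delta$ the tower of homotopy sheaves $\pi_{i}(f_{j}E/\ell)$ is pro-zero on smooth $F$-schemes of dimension $\leq\delta$ (cf. \cite{L2} and \cite[Section 5]{BEO}).
\item[(S4)] Let $q\geq 3$. In $S^{1}$-spectra and in $\PP^{1}$-spectra, consider the localizing subcategory generated by the objects $\G^{\wedge q}\wedge Y_{+}$ with $Y$ smooth, together with the $t$-structure generated by these objects. Passing to the underlying $S^{1}$-spectrum is an equivalence between the two hearts. This was conjectured in \cite{BY} and proven in \cite{Ba}.
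\end{itemize}

\begin{Lem}\label{Tower}
Let $n\geq 3$ and $N\geq 1$. There are $S^{1}$-spectra $C_{s}$, $s\geq 1$, with the following properties.
\begin{itemize}
\item[1)] $C_{s}$ is the spectrum of homotopy orbits for an action of the symmetric group $\Sigma_{s}$ on a finite sum of copies of $\Sigma^{s(n-2)+1}\G^{\wedge sn}/N^{s}$.
\item[2)] Let $A$ be ind-smooth and $x\in Um(A^{n})$. On $A$-algebras which are ind-smooth over $k$ and Noetherian of finite dimension, we have $\cF_{x}=\lim_{s}\cF_{x,s}$. Here $\cF_{x,0}=\ast$, and $\cF_{x,s}$ is the fiber of a natural map $\cF_{x,s-1}\rightarrow\Omega^{\infty}C_{s}$.
\item[3)] Each homotopy sheaf of the fiber of $\mu_{N}:\A^{n}\setminus 0\rightarrow\A^{n}\setminus 0$ is killed by a power of $N$.
\end{itemize}
\end{Lem}

\begin{proof}
The space $\A^{n}\setminus 0$ is equivalent to $X=S^{n-1}\wedge\G^{\wedge n}$, and $\mu_{N}$ corresponds to the $N$th power map on the last factor. Its degree in $GW(k)$ is $N$, because $-1$ is a square (cf. \cite{Mo} and \cite[Section 2.2]{Sy}).

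The presheaf $X$ takes simply connected values. We apply the Goodwillie tower of the identity to each of them (cf. \cite{Go} and \cite{J}). This gives natural fiber sequences of simply connected spaces
\[
T_{s}\rightarrow T_{s-1}\rightarrow\Omega^{\infty}\Sigma D_{s},\qquad D_{s}=(\partial_{s}\wedge X^{\wedge s})_{h\Sigma_{s}},
\]
where $T_{0}=\ast$ and $\partial_{s}$ is a finite sum of spheres of dimension $1-s$. The connectivity of $X\rightarrow T_{s}$ tends to infinity with $s$. These properties survive motivic localization.

Let $C_{s}$ be the cofiber of $\mu_{N}$ on $D_{s}$. Then 1) holds. We obtain 2) by letting $\cF_{x,s}$ be the fiber of $\mu_{N}:T_{s}\rightarrow T_{s}$ over the image of $x$. By 1) and the homotopy orbit spectral sequence, each homotopy sheaf of $C_{s}$ is killed by a power of $N$. Only finitely many $s$ contribute in each degree, so 3) follows.
\end{proof}

\subsection{Rigidity and Galois descent}\label{2.3}

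In this section, $\ell$ is a prime invertible in $k$. We call a henselian pair $(B,I)$ a \emph{tube} if $B$ is Noetherian and ind-\'etale over a smooth $k$-algebra. The quotient $B/I$ may be singular. We write $B\langle m\rangle$ for the henselization of $B[\Delta^{m}]$ along $IB[\Delta^{m}]$. It is again a tube.

\begin{Lem}\label{Curve}
Let $H$ be a homotopy invariant presheaf of $\Z/\ell$-modules with transfers and let $(B,I)$ be a tube. Then $H(B)\rightarrow H(B\langle m\rangle)$ is bijective.
\end{Lem}

\begin{proof}
It suffices to show, for all tubes, that the evaluations $H(B\langle 1\rangle)\rightarrow H(B)$ at $0$ and $1$ agree. Indeed, we can apply this to the tube $B\langle m\rangle$ and a linear contraction of $\Delta^{m}$.

We may assume that $X=\Spec(B)$ is connected, and we put $Z=\Spec(B/I)$. A class in $H(B\langle 1\rangle)$ comes from a connected affine \'etale $\A^{1}_{X}$-scheme $U$ with $U_{Z}=\A^{1}_{Z}$. The two evaluations are given by sections $s_{0},s_{1}:X\rightarrow U$.

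We first construct a good compactification. Let $\bar{U}$ be the normalization of $\PP^{1}_{X}$ in $U$, let $\mathcal{I}$ be the ideal of $D=\bar{U}\setminus U$, and let $S$ be the Cartier divisor $s_{0}(X)$, which has trivial normal bundle. As $S$ is affine, the maps
\[
H^{1}(\bar{U},\mathcal{I}((a-1)S))\rightarrow H^{1}(\bar{U},\mathcal{I}(aS))
\]
of finite $B$-modules are surjective. Hence they are bijective for large $a$, and then $\mathcal{I}(aS)$ has a section without zeros on $S$. This section defines $\phi:\bar{U}\rightarrow\PP^{1}_{X}$ with $\phi^{-1}(\infty)=S$ as a set and $D\subset\phi^{-1}(0)$.

Let $\bar{U}\rightarrow C\rightarrow\PP^{1}_{X}$ be the Stein factorization of $\phi$, and let $U'\subset U$ be the open set where $\phi$ is quasi-finite. As $\phi$ is non-constant on every fiber of $\A^{1}_{Z}\rightarrow Z$, the set $U'$ contains $U_{Z}$. All closed points of $X$ lie in $Z$, so $U'$ contains both sections. By Zariski's main theorem, $j:U'\rightarrow C$ is an open immersion. Its complement $C_{\infty}$ is proper over $X$. Over $Z$, it is the image of $D$ and so has finite fibers. Hence $C_{\infty}$ is finite over $X$. It lies in the affine open set $C\setminus S$.

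By \cite[Theorem 3.1]{SV}, the group of finite cycles of $U'$ over $X$ modulo homotopy is therefore $Pic(C,C_{\infty})$. The Kummer sequence gives
\[
Pic(C,C_{\infty})/\ell\hookrightarrow H^{2}_{et}(C,j_{!}\mu_{\ell})\cong H^{2}_{et}(C_{Z},j_{!}\mu_{\ell})\cong H^{0}(Z,\Z/\ell).
\]
The first isomorphism combines proper base change with its affine analogue \cite{Ga}. The second is the trace map of $\A^{1}_{Z}\rightarrow Z$. The composite is the degree, so $s_{0}-s_{1}$ is divisible by $\ell$ and acts as zero on $H(U')$.
\end{proof}

\begin{Prop}\label{Spectra}
Let $q\geq 3$ and let $E$ be the $S^{1}$-spectrum $\G^{\wedge q}/\ell$.
\begin{itemize}
\item[1)] $E(B)\rightarrow E(B\langle m\rangle)$ is an equivalence for every tube $(B,I)$.
\item[2)] If $F\supset k$ is a field of finite cohomological dimension with $\cd_{\ell}(F)\leq q$, then $E$ is a hypersheaf on the small \'etale site of $F$.
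\item[3)] If $F\supset k$ is separably closed, then $\pi_{i}E(F)=0$ for $i<q$.
\item[4)] If $B$ is the henselization of a smooth $k$-scheme at a point with residue field $\kappa$, then $E(B)\rightarrow E(\kappa)$ is an equivalence.
\end{itemize}
\end{Prop}

\begin{proof}
We prove 1)--3) for three classes of spectra in turn. These properties are stable under colimits and extensions. For 2), this holds because the cohomological dimension is finite (cf. \cite[Section 4]{CM}). In the first two steps, we may replace $F$ by its perfect closure (cf. \cite{EK}), and we work over the base field $F$ when proving 2) and 3).

First let $E=M(j)[j]$, where $j\geq q$ and $M$ is a connective effective motive with $\Z/\ell$-coefficients. Then 1) follows from Lemma \ref{Curve}. Suppose that $M$ is the motive of a smooth projective variety $Y$ of dimension $e$. By duality, the value of $M(a)$ on a finite extension $L$ of $F$ is
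\[
R\Gamma(Y_{L},\Z/\ell(a+e))[2e].
\]
If $a\geq\cd_{\ell}(F)$, the generic points of $Y_{L}$ have $\ell$-cohomological dimension $\leq a+e$. By the Beilinson--Lichtenbaum theorem (cf. \cite{V}) and the Bloch--Ogus theorem, this complex then agrees with its \'etale version. In view of (S1), this proves 2) for all $M$. If $F$ is algebraically closed, it also shows that a primitive $\ell$th root of unity induces an equivalence $M(F)\simeq M(j)(F)$ for all effective $M$. This proves 3).

Next let $E=E'/\ell$, where $E'$ is the $\PP^{1}$-spectrum $\G^{\wedge q}\wedge Y_{+}$ with $Y$ smooth. By (S2) and the first step, all the spectra $(E'/f_{j}E')/\ell$ satisfy 1)--3). By (S3), their homotopy groups on a tube or on an algebraic extension of $F$ form a tower which is pro-isomorphic to the corresponding homotopy group of $E$. So $E$ satisfies 1)--3). The same then holds for every $E'$ built from these spectra by colimits and extensions.

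Finally, consider the Postnikov tower of the $S^{1}$-spectrum $\G^{\wedge q}$ for the $t$-structure in (S4). By (S4), its layers underlie $\PP^{1}$-spectra $E'$ as in the second step. The fiber of the map to its $i$th stage is $i$-connected. This proves 1)--3).

For 4), note that $B$ is the henselization of $\kappa[z_{1},\dots,z_{c}]$ at the origin, since $k$ is perfect. Regard $B$ as a tube along its maximal ideal. The substitution $z_{i}\mapsto tz_{i}$ defines a map $B\rightarrow B\langle 1\rangle$ whose evaluations are the identity and the composite $B\rightarrow\kappa\rightarrow B$. So 4) follows from 1).
\end{proof}

\subsection{Roots of unimodular elements}\label{2.4}

In this section, $n=r+1\geq 3$ and $N$ is invertible in $k$.

\begin{Prop}\label{Fields}
Let $F\supset k$ be a field and $x\in Um(F^{n})$.
\begin{itemize}
\item[1)] If $F$ is separably closed, then $\cF_{x}(F)$ is $(2r-1)$-connected and each of its homotopy groups is killed by a power of $N$.
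\item[2)] If $F$ has finite cohomological dimension and $\cd_{\ell}(F)\leq r+1$ for all primes $\ell\mid N$, then $\cF_{x}$ is a hypersheaf on the small \'etale site of $F$.
\end{itemize}
\end{Prop}

\begin{proof}
We combine Lemma \ref{Tower} with Proposition \ref{Spectra} for $q=sn$. In case 1), the homotopy of $C_{s}(F)$ vanishes below the degree $s(n-2)+1+sn=2sr+1$. In case 2), each $C_{s}$ is a hypersheaf, and hypersheaves are stable under limits.
\end{proof}

The next proposition allows us to pass to singular rings.

\begin{Prop}\label{Henselian}
Let $O$ be any henselian local $k$-algebra and let $\kappa$ be its residue field.
\begin{itemize}
\item[1)] For $x\in Um(O^{n})$, the map $\cF_{x}(O)\rightarrow\cF_{x}(\kappa)$ is an equivalence.
\item[2)] If $r!\in k^{\times}$, every unimodular element of $O[\Delta^{m}]^{n}$ has free cokernel.
\end{itemize}
\end{Prop}

\begin{proof}
By a limit argument, we may assume that $O=B/I$, where $B$ is the henselization of an affine space at a point. Then $(B,I)$ is a tube. By parts 1) and 4) of Proposition \ref{Spectra}, the map $B\langle m\rangle\rightarrow\kappa[\Delta^{m}]$ induces an equivalence on each $C_{s}$. By Lemma \ref{Tower}, the square
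\[
\begin{array}{ccc}
\cS_{n}(B\langle m\rangle)&\xrightarrow{\ \mu_{N}\ }&\cS_{n}(B\langle m\rangle)\\
\downarrow&&\downarrow\\
\cS_{n}(\kappa[\Delta^{m}])&\xrightarrow{\ \mu_{N}\ }&\cS_{n}(\kappa[\Delta^{m}])
\end{array}\eqno(\ast)
\]
is cartesian. The spaces in the bottom row are equivalent to the connected space $\cS_{n}(\kappa)$. By the realization lemma, the square remains cartesian after realization in $m$.

Now consider the maps
\[
Um(B\langle\bullet\rangle^{n})\longrightarrow|\cS_{n}(B\langle\bullet\rangle)|\longrightarrow|\cS_{n}(O[\Delta^{\bullet}])|.
\]
They commute with $\mu_{N}$ and with the maps to $|\cS_{n}(\kappa[\Delta^{\bullet}])|$. We claim that their composite is an equivalence. It factors through the map $\cS_{n}(O)\rightarrow|\cS_{n}(O[\Delta^{\bullet}])|$, which is an equivalence by the homotopy invariance of $\cS_{n}$. Since $I$ lies in the Jacobson radical of $B\langle m\rangle$, the map $Um(B\langle\bullet\rangle^{n})\rightarrow\cS_{n}(O)$ is a base change of
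\[
B\langle\bullet\rangle^{n}\rightarrow O[\Delta^{\bullet}]^{n}.
\]
The kernel of this surjection of simplicial groups is a module over the contractible simplicial ring $k[\Delta^{\bullet}]$, and so is contractible. Thus the surjection is a trivial Kan fibration, which proves the claim. Consequently, the analogue of $(\ast)$ for $O\rightarrow\kappa$ is a retract of a cartesian square. This proves 1).

For 2), take $N=r!$ and lift the element to $B\langle m\rangle$. By $(\ast)$, the lift is connected by homotopies to an element of the form $\mu_{r!}(x')$. As $B\langle m\rangle$ is ind-smooth, homotopies do not change the cokernel (cf. \cite{Li}). We conclude by Suslin's theorem.
\end{proof}

Results like 2) under restrictions on the dimension are due to Roitman \cite{Ro} and Rao \cite{Ra}.

\begin{Kor}\label{Sheaf}
Let $P$ be a projective module of rank $r\geq 2$ over a $k$-algebra $R$ and assume that $r!\in k^{\times}$. Then $P(x)$ is extended from $A$ for every $R$-algebra $A$ and every simplex $x$ of $\cS_{P}(A)$. Hence $\cS_{P}$ and all $\cF_{x}$ are Nisnevich sheaves on $\Spec(R)$.
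\end{Kor}

\begin{proof}
By Proposition \ref{Henselian}, the module $P(x)$ becomes free on an \'etale covering of $\Spec(A)$. Now apply Lemma \ref{Patching} and Proposition \ref{Descent}.
\end{proof}

\section{Results}\label{3}

We begin with the analogue of Suslin's completion theorem for projective modules. It holds in every characteristic.

\begin{Thm}\label{T3.1}
Let $r\geq 2$ and $d\geq 0$. There is a power $N$ of $d!$ such that $P(\mu_{N}x)\cong P$ for every $k$-algebra $R$ of Krull dimension $\leq d$, every projective $R$-module $P$ of rank $r$ and every $x\in Um(P\oplus R)$. If $r>d$, one can take $N=1$.
\end{Thm}

\begin{proof}
Let $M^{i}$ be the $i$th $\A^{1}$-homotopy sheaf of $BGL_{r}$. We first show that $M^{i}_{-i-1}$ is killed by a power of $i!$. For $m\geq r$, the kernel of $\pi_{i}(BGL_{m})\rightarrow\pi_{i}(BGL_{m+1})$ is the cokernel of
\[
\pi_{i}(GL_{m+1})\rightarrow\pi_{i}(\A^{m+1}\setminus 0).
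\]
It vanishes if $m>i$. By Suslin's theorem, $\mu_{m!}$ factors through $GL_{m+1}$ up to homotopy. So the cokernel is killed by a power of $m!$, by Lemma \ref{Tower}. Hence the kernel of $M^{i}\rightarrow\pi_{i}(BGL)=\mathbf{K}_{i}$ is killed by a power of $i!$. Since $(\mathbf{K}_{i})_{-i-1}=0$, our assertion follows.

The module $P$ is pulled back from a vector bundle $\mathcal{P}$ on a smooth affine $k$-scheme $Y$, namely a scheme of idempotent matrices. Let $X\rightarrow Y$ be the complement of the zero section in $\mathcal{P}\oplus\cO$, and embed $Y$ in $X$ by the section $(0,1)$. Let $\mathcal{Q}$ be the quotient of $\mathcal{P}\oplus\cO$ on $X$ by the tautological section. The maps $\mu_{N}$ act on $X$ over $Y$ and fix $Y$. The bundles $\mathcal{P}$ and $\mu_{N}^{*}\mathcal{Q}$ define maps $X\rightarrow BGL_{r}$ which agree on $Y$.

We claim that for every $i\leq d$ there is a power $N$ of $d!$, independent of $Y$, such that these maps become homotopic relative to $Y$ in the Postnikov stage $\tau_{\leq i}BGL_{r}$. This is clear for $i=0$. Given such a homotopy for $i-1$, the obstruction to lifting it lies in $H^{i}(X,Y;\widetilde{M}^{i})$, where $\widetilde{M}^{i}$ is the twist of $M^{i}$ by $\det\mathcal{P}$.

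Locally on $Y$, the scheme $X$ is the product with $\A^{r+1}\setminus 0\simeq S^{r}\wedge\G^{\wedge(r+1)}$. So the reduced derived direct image of $\widetilde{M}^{i}$ is a single sheaf $\mathcal{M}$ in degree $r$. This sheaf is locally isomorphic to $M^{i}_{-r-1}$, and $\mu_{N'}^{*}$ acts on it as multiplication by $N'$. The obstruction group is thus $H^{i-r}(Y,\mathcal{M})$. By the coniveau spectral sequence, it is a subquotient of
\[
\bigoplus_{y\in Y^{(i-r)}}M^{i}_{-i-1}(k(y)).
\]
It is therefore zero for $i<r$, and in general it is killed by a fixed power $N'$ of $d!$. Pulling the homotopy back along $\mu_{N'}$ kills the obstruction. This proves the claim, with $N=1$ if $r>d$.

Let $\mathcal{J}$ be the Nisnevich sheaf on $X$ of paths from $\mathcal{P}$ to $\mu_{N}^{*}\mathcal{Q}$ in $BGL_{r}$. On affine schemes, it is the simplicial set of isomorphisms from Proposition \ref{Descent}. By the claim for $i=d$, the sheaf $\tau_{\leq d-1}\mathcal{J}$ has a global section. The element $x$ defines a morphism $x:\Spec(R)\rightarrow X$. Inverse images commute with truncation, so $x^{-1}\mathcal{J}$ has a global section by Theorem \ref{HomotopyDimension}. This sheaf maps to
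\[
A\mapsto Isom\bigl(P\otimes A[\Delta^{\bullet}],P(\mu_{N}x)\otimes A[\Delta^{\bullet}]\bigr),
\]
because the latter is a sheaf by Proposition \ref{Descent}. Its value at $R$ is therefore non-empty.
\end{proof}

Next we extract roots. Only the primes dividing the exponent matter, so we state the result in this sharper form.

\begin{Thm}\label{T3.2}
Let $R$ be a $k$-algebra of finite Krull dimension whose residue fields have finite cohomological dimension. Let $P$ be a projective $R$-module of rank $r\geq 2$, and let $N\geq 1$ with $N\cdot r!\in k^{\times}$. Assume that for all primes $\ell\mid N$
\begin{itemize}
\item[(a)] $\cd_{\ell}(\kappa)\leq r+1$ for every residue field $\kappa$ of $R$;
\item[(b)] $\cd_{\ell}(R)\leq 2r$.
\end{itemize}
Then for every $x\in Um(P\oplus R)$ there is an automorphism $\varphi(t)$ of $(P\oplus R)[t]$ with $\varphi(0)=id$ such that $\varphi(1)x$ has the form $(p,a^{N})$.
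\end{Thm}

\begin{proof}
Let $d=\dim(R)$ and $m=d+r+1$. By Corollary \ref{Sheaf}, $\cF_{x}$ is a Nisnevich sheaf on $\Spec(R)$. Let $\mathcal{G}$ be the $m$-truncation of its \'etale sheafification.

By Propositions \ref{Henselian} and \ref{Fields}, the geometric stalks of $\mathcal{G}$ are $(2r-1)$-connected, and their homotopy groups are killed by powers of $N$. The obstructions to a global section of $\mathcal{G}$ lie in the groups
\[
H^{i+1}_{et}(\Spec(R),\pi_{i}\mathcal{G}),\qquad 2r\leq i\leq m.
\]
They vanish by (b), so $\mathcal{G}(R)$ is non-empty.

We now consider $\cF_{x}\rightarrow\mathcal{G}$ as a map of Nisnevich sheaves. Let $O$ be the henselization of an \'etale $R$-algebra at a prime and let $\kappa$ be its residue field. As $\mathcal{G}$ is truncated and $O$ is henselian, the stalk of $\mathcal{G}$ at $O$ is the space of sections of its inverse image on the \'etale site of $\kappa$. Applying Proposition \ref{Henselian} to $O$ and to its strict henselization, we identify the map on stalks with
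\[
\cF_{x}(\kappa)\longrightarrow\Gamma\bigl(\kappa_{et},\tau_{\leq m}(\cF_{x}|_{\kappa_{et}})\bigr).
\]
By (a) and Proposition \ref{Fields}, $\cF_{x}|_{\kappa_{et}}$ is a hypersheaf. So each fiber of this map is the space of sections of an $m$-connected hypersheaf whose homotopy sheaves have no cohomology above degree $r+1$. Such a space is $d$-connected. By Theorem \ref{HomotopyDimension}, $\cF_{x}(R)$ is non-empty.

This means that $x$ is connected to some $\mu_{N}(x')$ by a chain of homotopies $z(t)\in Um((P\oplus R)[t])$. For each of them, $P(z(t))$ is extended from $R$ by Corollary \ref{Sheaf}. Hence $z(t)=\psi(t)z(0)$ for an automorphism $\psi(t)$, which we can normalize so that $\psi(0)=id$. The product of these automorphisms is the required $\varphi(t)$.
\end{proof}

\begin{Thm}\label{T3.3}
Let $R$ be a $k$-algebra of Krull dimension $\leq d$ whose residue fields have finite cohomological dimension, and assume that $d!\in k^{\times}$. Let $r$ be an integer such that (a) and (b) of Theorem \ref{T3.2} hold for all primes $\ell\leq d$. Then every projective $R$-module of rank $\geq r$ is cancellative.
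\end{Thm}

\begin{proof}
The hypotheses remain true if we increase $r$. We can cancel one free summand at a time, so it suffices to show that $P(x)\cong P$ for $P$ of rank $r\geq 2$ and $x\in Um(P\oplus R)$. Let $N$ be as in Theorem \ref{T3.1}. If $r>d$, then $N=1$ and we are done. Otherwise $N\cdot r!\in k^{\times}$, and Theorem \ref{T3.2} gives $x'$ with $P(x)\cong P(\mu_{N}x')$. This module is isomorphic to $P$ by Theorem \ref{T3.1}.
\end{proof}

We now verify the hypotheses in several situations.

\begin{Kor}\label{C3.4}
Let $k$ be algebraically closed with $d!\in k^{\times}$. Let $R$ be a $k$-algebra whose residue fields have transcendence degree $\leq d$ over $k$ and cohomological dimension $\leq c$. Then projective $R$-modules of rank $\geq\max(c-1,d/2)$ are cancellative.
\end{Kor}

\begin{proof}
Every minimal prime of a subalgebra of $R$ is contracted from $R$. So $R$ is a filtered union of affine algebras of dimension $\leq d$. Hence $\dim(R)\leq d$, and $\cd_{\ell}(R)\leq d$ by Artin's vanishing theorem.
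\end{proof}

If $R$ is affine of dimension $d\geq 2$, then $c=d$ and we get the bound $d-1$. More generally, let $A^{+}$ be the integral closure of an affine domain of dimension $\delta$ in an algebraic closure of its fraction field. Its residue fields are algebraically closed. If $R$ is a finitely generated $A^{+}$-algebra with fibers of dimension $\leq e$, the corollary applies with $d=\delta+e$ and $c=e$. We then get the topological bound $d/2$ whenever $e\leq\delta+2$.

\begin{Kor}\label{C3.5}
Let $V$ be a valuation ring which contains $\mathbb{Q}$ and has algebraically closed fraction field. Let $R$ be a finitely presented $V$-algebra with fibers of dimension $\leq e$. Then projective $R$-modules of rank $\geq e-1$ are cancellative.
\end{Kor}

\begin{proof}
The ring $V$ contains $k=\overline{\mathbb{Q}}$. By a limit argument, we may assume that $V$ has finite rank, so that $R$ has finite Krull dimension. The residue fields of $V$ are algebraically closed, so those of $R$ have cohomological dimension $\leq e$. We show that $\cd_{\ell}(R)\leq e+1$; then Theorem \ref{T3.3} applies with $r=\max(2,e-1)$.

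A constructible sheaf on $X=\Spec(R)$ is a finite extension of sheaves which are extended by zero from a single fiber. After replacing $V$ by a quotient, it suffices to consider $j_{!}G$, where $j$ is the inclusion of the generic fiber. By Artin's theorem, $R\Gamma(X,Rj_{*}G)$ lies in degrees $\leq e$. This suffices if $V$ is a field.

Otherwise let $\mathfrak{p}$ be the prime of height one and let $i$ be the inclusion of $X'=X\otimes V/\mathfrak{p}$. By \cite[Theorem 4.1]{HS}, a constructible complex over such a valuation ring is universally locally acyclic if and only if it is the direct image of its generic restriction. So $i^{*}Rj_{*}G$ is the direct image of its restriction $\Psi G$ to the fiber over $\mathfrak{p}$. The nearby cycles functor $\Psi$ is exact for the perverse $t$-structures (cf. \cite[Section 6]{HS}). By Artin's theorem again, $R\Gamma(X',i^{*}Rj_{*}G)$ lies in degrees $\leq e$. We conclude with the triangle $j_{!}G\rightarrow Rj_{*}G\rightarrow i_{*}i^{*}Rj_{*}G$.
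\end{proof}

\begin{Kor}\label{C3.6}
Let $k$ be an algebraically closed complete non-archimedean field in whose residue field $d!\neq 0$, and let $R$ be an affinoid $k$-algebra of dimension $d$. Then projective $R$-modules of rank $\geq d-1$ are cancellative.
\end{Kor}

\begin{proof}
Let $\ell\neq char(k)$ be a prime. Put $\varepsilon=1$ if $\ell$ is the residue characteristic and $\varepsilon=0$ otherwise. By \cite[Section 7]{BM}, every affinoid $k$-algebra $A$ satisfies $\cd_{\ell}(A)\leq\dim(A)+\varepsilon$.

Let $A=R/\mathfrak{p}$ for a prime $\mathfrak{p}$, and let $j$ be the inclusion of a principal open subset of $\Spec(A)$. Affinoid algebras are excellent. By Gabber's affine Lefschetz theorem (cf. \cite[Expos\'e XV]{ILO}), the sheaf $R^{q}j_{*}G$ is supported in dimension $\leq d-q$ for every constructible $\ell$-torsion sheaf $G$. The Leray spectral sequence bounds the $\ell$-cohomological dimension of the open subset by $d+\varepsilon$. In the limit, the same bound holds for the fraction field of $A$. Since $\varepsilon=0$ for $\ell\leq d$, Theorem \ref{T3.3} applies with $r=\max(2,d-1)$.
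\end{proof}

Finally, we check that each of the two hypotheses is needed as it stands.

\begin{Prop}\label{P3.7}
Theorem \ref{T3.3} becomes false if $r+1$ is replaced by $r+2$ in (a), or if $2r$ is replaced by $2r+1$ in (b).
\end{Prop}

\begin{proof}
For every prime $r$, there is a smooth affine $\mathbb{C}$-algebra of dimension $r+2$ with a non-free stably free module of rank $r$ (cf. \cite{MK}). It satisfies (b), since $r+2\leq 2r$, and its residue fields have cohomological dimension $\leq r+2$.

For any $r\geq 2$, let $R$ be the ring of complex-valued continuous semialgebraic functions on the sphere $S^{2r+1}\subset\mathbb{C}^{r+1}$. The ring of real-valued such functions has real closed residue fields (cf. \cite{Sw}), so the residue fields of $R$ are algebraically closed and (a) holds. Semialgebraic maps do not raise dimension, so finitely generated subalgebras of $R$ have dimension $\leq 2r+1$. Hence $\dim(R)\leq 2r+1$ and $\cd_{\ell}(R)\leq 2r+1$. The row of coordinate functions is unimodular. It is not completable, because $U(r+1)\rightarrow S^{2r+1}$ has no continuous section.
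\end{proof}

\begin{thebibliography}{AHW2}

\bibitem[ABH]{ABH} A. Asok, T. Bachmann, M. J. Hopkins, \emph{On $\PP^{1}$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.
\bibitem[AF]{AF} A. Asok, J. Fasel, \emph{A cohomological classification of vector bundles on smooth affine threefolds}, Duke Math. J. 163 (2014).
\bibitem[AHW1]{AHW1} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^{1}$-homotopy theory I}, Duke Math. J. 166 (2017).
\bibitem[AHW2]{AHW2} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^{1}$-homotopy theory II}, Geom. Topol. 22 (2018).
\bibitem[Ba]{Ba} T. Bachmann, \emph{The zeroth $\PP^{1}$-stable homotopy sheaf of a motivic space}, J. Inst. Math. Jussieu 22 (2023).
\bibitem[BEO]{BEO} T. Bachmann, E. Elmanto, P. A. {\O}stv{\ae}r, \emph{Stable motivic invariants are eventually \'etale local}, arXiv:2003.04006.
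\bibitem[BY]{BY} T. Bachmann, M. Yakerson, \emph{Towards conservativity of $\G_{m}$-stabilization}, Geom. Topol. 24 (2020).
\bibitem[BFL]{BFL} S. Banerjee, J. Fasel, S. Lerbet, \emph{Suslin's cancellation conjecture on smooth real affine varieties with few real points}, arXiv:2608.17890.
\bibitem[BM]{BM} B. Bhatt, A. Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).
\bibitem[Bo]{Bo} M. V. Bondarko, \emph{$\Z[1/p]$-motivic resolution of singularities}, Compos. Math. 147 (2011).
\bibitem[CM]{CM} D. Clausen, A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).
\bibitem[EK]{EK} E. Elmanto, A. A. Khan, \emph{Perfection in motivic homotopy theory}, Proc. Lond. Math. Soc. 120 (2020).
\bibitem[F]{F} J. Fasel, \emph{Suslin's cancellation conjecture in the smooth case}, arXiv:2111.13088.
\bibitem[FRS]{FRS} J. Fasel, R. A. Rao, R. G. Swan, \emph{On stably free modules over affine algebras}, Publ. Math. IH\'ES 116 (2012).
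\bibitem[FY]{FY} J. Fasel, M. Yakerson, \emph{Vector bundles on singular surfaces and threefolds}, arXiv:2610.22679.
\bibitem[Ga]{Ga} O. Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. 87 (1994).
\bibitem[Go]{Go} T. G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003).
\bibitem[HS]{HS} D. Hansen, P. Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. 3 (2023).
\bibitem[HKO]{HKO} M. Hoyois, S. Kelly, P. A. {\O}stv{\ae}r, \emph{The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. 19 (2017).
\bibitem[ILO]{ILO} L. Illusie, Y. Laszlo, F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).
\bibitem[J]{J} B. Johnson, \emph{The derivatives of homotopy theory}, Trans. Amer. Math. Soc. 347 (1995).
\bibitem[L1]{L1} M. Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).
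\bibitem[L2]{L2} M. Levine, \emph{Convergence of Voevodsky's slice tower}, Doc. Math. 18 (2013).
\bibitem[L3]{L3} M. Levine, \emph{Motivic tubular neighborhoods}, Doc. Math. 12 (2007).
\bibitem[Li]{Li} H. Lindel, \emph{On the Bass--Quillen conjecture concerning projective modules over polynomial rings}, Invent. Math. 65 (1981).
\bibitem[MK]{MK} N. Mohan Kumar, \emph{Stably free modules}, Amer. J. Math. 107 (1985).
\bibitem[Mo]{Mo} F. Morel, \emph{$\A^{1}$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.
\bibitem[Q]{Q} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976).
\bibitem[Ra]{Ra} R. A. Rao, \emph{The Bass--Quillen conjecture in dimension three but characteristic $\neq 2,3$ via a question of A. Suslin}, Invent. Math. 93 (1988).
\bibitem[Ro]{Ro} M. Roitman, \emph{On stably extended projective modules over polynomial rings}, Proc. Amer. Math. Soc. 97 (1986).
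\bibitem[Sch]{Sch} M. Schlichting, \emph{Euler class groups and the homology of elementary and general linear groups}, Adv. Math. 320 (2017).
\bibitem[Sw]{Sw} N. Schwartz, \emph{The basic theory of real closed spaces}, Mem. Amer. Math. Soc. 397 (1989).
\bibitem[S1]{S1} A. A. Suslin, \emph{A cancellation theorem for projective modules over algebras}, Dokl. Akad. Nauk SSSR 236 (1977).
\bibitem[S2]{S2} A. A. Suslin, \emph{On stably free modules}, Math. USSR Sbornik 31 (1977).
\bibitem[SV]{SV} A. Suslin, V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).
\bibitem[Sy]{Sy} T. Syed, \emph{Cancellation of vector bundles of rank $3$ with trivial Chern classes on smooth affine fourfolds}, arXiv:2010.07690.
\bibitem[Th]{Th} R. W. Thomason, \emph{Algebraic $K$-theory and \'etale cohomology}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).
\bibitem[V]{V} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

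\end{thebibliography}

\end{document}
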